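\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ph}{ph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Construction}[theorem]{Construction}

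\begin{document}

\title{A Kneser--Milnor theorem for high dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a stable version of the Kneser--Milnor prime decomposition theorem in every dimension $m\geq 4$ and for all fundamental groups. Call a compact manifold with boundary \emph{elementary} if it is a homotopy retract of a suspension, as the handlebodies $D^{p+1}\times S^{q}$ are. Up to boundary connected sum with elementary manifolds, every compact oriented smooth manifold with boundary is a sum of primes in exactly one way. For closed manifolds we deduce that $M\#N\cong M'\#N$ implies $M\#E\cong M'\#E'$, where $E$ and $E'$ are closed and elementary away from a point. We also prove that closed manifolds decompose uniquely into closed primes, up to connected sum with rationally elementary manifolds.
\end{abstract}

\maketitle

\section{Introduction}

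\subsection{Main result}
Fix an integer $m\geq 4$. Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. By a \emph{manifold with boundary} we mean a connected $m$-manifold with a distinguished boundary component, along which boundary connected sums $M\natural N$ are formed. If $M$ is a closed connected $m$-manifold, then $M^{\circ}$ denotes the complement of an open ball, so that $(M\#N)^{\circ}\cong M^{\circ}\natural N^{\circ}$.

High dimensional manifolds become more tractable after stabilization. Kreck \cite{Kr 99} classified $2n$-manifolds up to connected sum with $S^{n}\times S^{n}$. Galatius and Randal-Williams \cite{GRW 18} proved homological stability for diffeomorphism groups under the same operation, and Perlmutter \cite{P 18} proved it for boundary connected sum with $D^{p+1}\times S^{q}$, in a range of $p$ and $q$. Each of these theorems concerns one particular summand. Our subject is the structure of the sum operation on all manifolds at once.

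In dimension three this structure is given by the theorem of Kneser and Milnor \cite{Kn 29, Mi 62}: a closed oriented $3$-manifold is a connected sum of primes in exactly one way. In every dimension $m\geq4$ the same statement is false, and even cancellation fails \cite{B+ 19}. We show that unique factorization returns after stabilization by a class of generalized handlebodies.

A connected space is \emph{elementary} if it is a homotopy retract of a suspension, that is, if its Lusternik--Schnirelmann category is at most one. For instance, a manifold obtained by attaching disjoint handles to the boundary of a disk is elementary. For manifolds with boundary we write
\[
M\sim M' \quad\text{if}\quad M\natural H\cong M'\natural H' \ \text{ for some elementary $H$ and $H'$.}
\]
A manifold with boundary $P$ is \emph{prime} if it is not elementary and $P\sim M\natural M'$ implies that $M$ or $M'$ is elementary.

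\begin{theorem}\label{thm: main}
For every manifold with boundary $M$ there are primes $P_{1},\dots,P_{r}$, $r\geq0$, with
\[
M\sim P_{1}\natural\cdots\natural P_{r}.
\]
The primes are unique up to reordering and the relation $\sim$.
\end{theorem}

There is no hypothesis on the fundamental group, the boundary or the tangent bundle.

We call a closed manifold $E$ elementary if $E^{\circ}$ is. Homotopy spheres, the products $S^{p}\times S^{q}$, and $(n-1)$-connected manifolds of dimension $2n$ or $2n+1$ are examples. The primes of $M^{\circ}$ determine $M$ up to summands of this kind.

\begin{theorem}\label{thm: closed}
Let $M$ and $N$ be closed connected $m$-manifolds, and suppose that every prime occurs in $N^{\circ}$ at least as often as in $M^{\circ}$. Then $N\#E\cong M\#M'$ for some closed manifold $M'$ and some closed elementary manifold $E$. If all the multiplicities are equal, then $M'$ is elementary too.
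\end{theorem}

\begin{corollary}\label{cor: cancellation}
Let $M$ and $M'$ be closed connected $m$-manifolds. Suppose that $M\#N\cong M'\#N$ for some closed manifold $N$, or that $M^{\#k}\cong M'^{\#k}$ for some $k\geq1$. Then $M\#E\cong M'\#E'$ for some closed elementary manifolds $E$ and $E'$.
\end{corollary}

The primes of $M^{\circ}$ are constructed as manifolds with boundary. To obtain closed primes we enlarge the stabilizing class. A connected space is \emph{rationally elementary} if it is a homotopy retract of $L\vee L'$, where $L$ is elementary and $L'$ is simply connected and rationally equivalent to a wedge of spheres. Again we apply the term to a closed manifold $E$ when it applies to $E^{\circ}$. Such a manifold has free fundamental group. A simply connected $E$ is rationally elementary exactly when $H_{i}(E;\Q)$ is spanned by spherical classes for $0<i<m$. For closed manifolds write $M\approx M'$ if $M\#E\cong M'\#E'$ with $E$ and $E'$ rationally elementary. A closed manifold $P$ is a \emph{closed prime} if it is not rationally elementary and $P\approx M\#M'$ implies that $M$ or $M'$ is rationally elementary.

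\begin{theorem}\label{thm: closed primes}
For every closed connected $m$-manifold $M$ there are closed primes $P_{1},\dots,P_{r}$, $r\geq 0$, closed rationally elementary manifolds $E$ and $E'$, and a diffeomorphism
\[
M\#E\;\cong\;P_{1}\#\cdots\#P_{r}\#E'.
\]
The closed primes are unique up to reordering and the relation $\approx$.
\end{theorem}

We do not know whether Theorem \ref{thm: closed primes} remains true with ``elementary'' in place of ``rationally elementary''. We also prove that diffeomorphisms permute the prime summands. This is Theorem \ref{thm: permutation}, which we state in Section \ref{section: diffeomorphisms} once the necessary language is available.

\subsection{Ideas behind the proof}
The closest earlier result is due to Kreck, L\"uck and Teichner \cite{KLT 95}, who proved existence and uniqueness of prime decompositions of $4$-manifolds up to simply connected summands. In that dimension the primes correspond to free factors of the fundamental group. In higher dimensions there are simply connected primes as well (Remark \ref{remark: examples}). In homotopy theory, Wilkerson \cite{Wi 75} and Gray \cite{Gr 06} proved unique decomposition theorems for co-$H$-spaces at a prime. Those are the spaces that we discard.

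Our guide is the theory of direct products of groups. In the Krull--Remak--Schmidt theorem the projections belonging to two decompositions commute modulo the center, and Oger \cite{Og 95} showed that, for a large class of groups, uniqueness and cancellation are restored by allowing infinite cyclic factors. Here the role of the center is played by maps that factor through a suspension. The reason is that the union of two transverse disks has the homotopy type of the suspension of their intersection. Two separating disks cut a manifold into four quadrants, and each quadrant, together with a neighborhood of the two disks, is a summand of a common refinement.

It remains to show that the process of splitting stops. Kneser's normal surface argument is not available. We use Grushko's theorem for the summands that carry the fundamental group. For the others we use a finitely generated abelian group, namely the endomorphisms of homology modulo those that factor through suspensions.

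For Theorem \ref{thm: closed primes} each quadrant has to be closed up. The obstruction is a collection of relative Pontryagin numbers. We show that it vanishes by combining Fitting's lemma with the Hattori--Stong theorem, and we then construct the filling by rational surgery in the manner of Barge and Sullivan \cite{Ba 76, Sul 77}. To recognize the result as rationally elementary we use the cyclic symmetry of the Quillen model of a Poincar\'e complex, an idea which goes back to Stasheff \cite{Sta 83}.

\subsection{Plan of the paper}
Section \ref{section: elementary} collects the properties of elementary maps and reduces Theorem \ref{thm: main} to a refinement property and a finiteness property. These are proved in Sections \ref{section: refinement} and \ref{section: finiteness}. Theorem \ref{thm: closed} is proved in Section \ref{section: closed}, and Theorem \ref{thm: closed primes} in Section \ref{section: closed primes}. Section \ref{section: diffeomorphisms} treats diffeomorphism groups. Appendix \ref{appendix} contains the calculation with Pontryagin numbers.

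\section{Elementary Maps and Stabilization}\label{section: elementary}
All spaces have the homotopy type of CW complexes.

\begin{definition}
A map $f:U\to W$ of connected spaces is \emph{elementary} if it factors up to homotopy through the suspension of a non-empty space.
\end{definition}

Equivalently, $f$ lifts up to homotopy along the evaluation map $\ev:\Sigma\Omega W\to W$, and the lift can then be chosen to respect base points (see \cite{CLOT 03}). A space is elementary exactly when its identity map is. The next lemma is immediate from these descriptions, since a suspension has no non-trivial cup products and a simply connected suspension is rationally a wedge of spheres.

\begin{lemma}\label{lemma: basic}
Elementary maps have the following properties.
\begin{enumerate}
\item[(i)] A composite is elementary if one of its factors is. In particular, a homotopy retract of an elementary space is elementary.
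\item[(ii)] A map $U\vee U'\to W$ is elementary if and only if both of its restrictions are.
\item[(iii)] An elementary map $f:U\to W$ kills all products of cohomology classes of positive degree. If $W$ is simply connected, then $f_{*}\widetilde{H}_{*}(U;\Q)$ lies in the span of the spherical classes.
\end{enumerate}
\end{lemma}

We will often use the fact that, for a null-homotopic map $A\to U$ with $A$ non-empty,
\begin{equation}\label{eq: cone}
U\cup\Cone(A)\simeq U\vee\Sigma A.
\end{equation}

Since $M\natural N\simeq M\vee N$, the class of elementary manifolds is closed under sums and summands. Hence $\sim$ is an equivalence relation, and its classes $[M]$ form a commutative monoid $\mathcal{M}^{\partial}$ in which $[M]=0$ if and only if $M$ is elementary. In the same way the $\approx$-classes of closed manifolds form a commutative monoid $\mathcal{M}^{\Q}$, whose zero class consists of the rationally elementary manifolds. Theorems \ref{thm: main} and \ref{thm: closed primes} say that these two monoids are free. Both satisfy condition (i) of the following standard criterion. An \emph{atom} is a non-zero element that is not a sum of two non-zero elements.

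\begin{lemma}\label{lemma: monoid}
Let $\mathcal{M}$ be a commutative monoid such that:
\begin{enumerate}
\item[(i)] $x+y=0$ implies $x=y=0$;
\item[(ii)] if $x_{1}+x_{2}=y_{1}+y_{2}$, then there are $z_{ij}$ with $x_{i}=z_{i1}+z_{i2}$ and $y_{j}=z_{1j}+z_{2j}$;
\item[(iii)] for each $x$, the number of terms in an expression of $x$ as a sum of non-zero elements is bounded.
\end{enumerate}
Then $\mathcal{M}$ is the free commutative monoid on its atoms.
\end{lemma}

\begin{proof}
An expression with the largest possible number of terms consists of atoms. Suppose that $\sum x_{i}=\sum y_{j}$, where all terms are atoms. By (ii) and induction there is a matrix $(z_{ij})$ with row sums $x_{i}$ and column sums $y_{j}$. By (i), each row and each column has exactly one non-zero entry. This matches the $x_{i}$ with the $y_{j}$.
\end{proof}

\section{Common Refinements}\label{section: refinement}
In this section we verify condition (ii) of Lemma \ref{lemma: monoid} for $\mathcal{M}^{\partial}$. We begin with the geometric construction on which the rest of the paper depends.

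\begin{Construction}\label{construction: quadrants}
Let $X=X_{1}\natural X_{2}=Y_{1}\natural Y_{2}$. We regard $X_{1},X_{2}$ as the two sides of a properly embedded $(m-1)$-disk $\Delta\subset X$, and $Y_{1},Y_{2}$ as the two sides of another such disk $\Delta'$. After an isotopy of the second decomposition, the disks are transverse, and their boundaries are transverse in $\partial X$ and have a point in common. Put
\[
C=\Delta\cap\Delta',\qquad A_{j}=\Delta\cap Y_{j},\qquad B_{i}=\Delta'\cap X_{i},\qquad Q_{ij}=X_{i}\cap Y_{j}.
\]
These manifolds are non-empty and may be disconnected. The \emph{quadrant} $Q_{ij}$ has frontier $A_{j}\cup_{C}B_{i}$. The inclusion $B_{i}\to X_{i}$ is null-homotopic, because $B_{i}$ lies in a disk in $X$ and $X_{i}$ is a retract of $X$.

Let $K$ be a regular neighborhood of $\Delta\cup\Delta'$, formed from product neighborhoods of the two disks. For a set $S$ of indices $ij$, let
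\[
X(S)=K\cup\bigcup_{ij\in S}Q_{ij},
\]
with corners smoothed. Every component of a quadrant meets $\Delta\cup\Delta'$, so $X(S)$ is connected. We distinguish the boundary component containing $\partial\Delta\cup\partial\Delta'$. Finally, put $Z_{ij}=X(\{ij\})$.
\end{Construction}

\begin{theorem}\label{thm: refinement}
We have $X_{i}\sim Z_{i1}\natural Z_{i2}$ and $Y_{j}\sim Z_{1j}\natural Z_{2j}$. The manifold $Z_{ij}$ is elementary if and only if the space $Q_{ij}\cup\Cone(A_{j})$ is.
\end{theorem}

\begin{proof}
Both disks are properly embedded in $X(S)$ and separate it, so
\begin{equation}\label{eq: two cuts}
X(S)=(X(S)\cap X_{1})\,\natural\,(X(S)\cap X_{2})=(X(S)\cap Y_{1})\,\natural\,(X(S)\cap Y_{2}).
\end{equation}
The manifold $X(\emptyset)=K$ is homotopy equivalent to $\Delta\cup_{C}\Delta'\simeq\Sigma C$. It is therefore elementary, and so are its summands $K\cap X_{i}$ and $K\cap Y_{j}$. Taking $S=\{ij\}$ in \eqref{eq: two cuts} gives
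\begin{equation}\label{eq: halves}
Z_{ij}\cap X_{i}\;\sim\;Z_{ij}\;\sim\;Z_{ij}\cap Y_{j}.
\end{equation}
Taking $S=\{i1,i2\}$ gives
\begin{equation}\label{eq: row}
X_{i}\,\natural\,(K\cap X_{3-i})=X(S)=(Z_{i1}\cap Y_{1})\,\natural\,(Z_{i2}\cap Y_{2}).
\end{equation}
Thus $X_{i}\sim Z_{i1}\natural Z_{i2}$, and the statement for $Y_{j}$ is symmetric. The last assertion follows from \eqref{eq: halves}, since $Z_{ij}\cap X_{i}$ deformation retracts to $Q_{ij}\cup_{A_{j}}\Delta$.
\end{proof}

\begin{remark}\label{remark: spheres}
We will use the same notation when $X$ is a connected manifold, closed or not, and $\Delta,\Delta'$ are separating $(m-1)$-spheres in its interior. After an isotopy they are transverse and $C\neq\emptyset$. Delete a small open ball centered at a point of $C$ and distinguish the new boundary component. This turns the spheres into disks as in Construction \ref{construction: quadrants}. It changes neither the diffeomorphism types of the sides $X_{i}$ and $Y_{j}$ nor the homotopy types of the pairs $(Q_{ij},A_{j})$ and $(X_{i},B_{i})$. Hence Theorem \ref{thm: refinement} applies, and $B_{i}\to X_{i}$ is again null-homotopic.
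\end{remark}

\section{Finiteness of Decompositions}\label{section: finiteness}
The goal of this section is condition (iii) of Lemma \ref{lemma: monoid}.

\begin{theorem}\label{thm: finiteness}
For every manifold with boundary $M$ there is an integer $\nu(M)$ with the following property. If $M\sim Z_{1}\natural\cdots\natural Z_{r}$ and no $Z_{i}$ is elementary, then $r\leq\nu(M)$.
\end{theorem}

The bound has to be independent of the elementary manifolds hidden in the symbol $\sim$. For this reason it does not follow from the additivity of homology.

\subsection{An algebraic invariant}
For connected spaces $U$ and $W$, let
\[
J(U,W)\subset\Hom(\widetilde{H}_{*}(U;\Z),\widetilde{H}_{*}(W;\Z))
\]
be the subgroup generated by the homomorphisms induced by elementary maps. These subgroups are preserved by composition on either side with homomorphisms induced by arbitrary maps.

\begin{lemma}\label{lemma: detection}
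If $U$ is simply connected and $\Id\in J(U,U)$, then $U$ is elementary.
\end{lemma}

\begin{proof}
Put $L=\Sigma\Omega U$, a simply connected suspension. By hypothesis there are maps $g_{k}:U\to L$ and integers $n_{k}$ such that $\beta=\sum n_{k}(g_{k})_{*}$ satisfies $\ev_{*}\beta=\Id$. Using the group structure on $[L,L]$, form
\[
e=\sum n_{k}(g_{k}\circ\ev)\qquad\text{and}\qquad e'=\Id-e.
\]
On reduced homology these maps induce the complementary idempotents $\beta\ev_{*}$ and $\Id-\beta\ev_{*}$. Let $L_{e}$ and $L_{e'}$ be their mapping telescopes. The composite $L\to L\vee L\to L_{e}\vee L_{e'}$ is a homology isomorphism of simply connected spaces, and so a homotopy equivalence. Its inverse carries $\widetilde{H}_{*}(L_{e})$ isomorphically onto the image of $\beta$. It follows that $L_{e}\to L\to U$ is a homotopy equivalence, so $U$ is a homotopy retract of $L$.
\end{proof}

For a finite connected complex $W$, consider the finitely generated abelian group
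\[
\mathcal{R}(W)=\End(\widetilde{H}_{*}(W;\Z))/J(W,W).
\]
Let $\mu(W)$ be its rank plus the length of a composition series of its torsion subgroup.

\begin{proposition}\label{prop: simply connected bound}
Suppose that $W\vee L\simeq U_{0}\vee U_{1}\vee\cdots\vee U_{r}$, where $L$ is elementary and $U_{1},\dots,U_{r}$ are simply connected and not elementary. Then $r\leq\mu(W)$.
\end{proposition}

\begin{proof}
Let $a_{i}:\widetilde{H}_{*}(W)\to\widetilde{H}_{*}(U_{i})$ and $b_{i}:\widetilde{H}_{*}(U_{i})\to\widetilde{H}_{*}(W)$ be induced by the components of the equivalence and of its inverse. The difference $\delta_{ij}\Id-a_{i}b_{j}$ is induced by a map $U_{j}\to L\to U_{i}$, so it lies in $J(U_{j},U_{i})$.

For $1\leq i\leq r$ let $v_{i}\in\mathcal{R}(W)$ be the class of $b_{i}a_{i}$, and suppose that $\sum n_{j}v_{j}=0$. Composing with $a_{i}$ on the left and $b_{i}$ on the right gives $n_{i}\Id\in J(U_{i},U_{i})$, and hence $n_{i}v_{i}=0$. The cyclic groups generated by the $v_{i}$ therefore form a direct sum. The same calculation and Lemma \ref{lemma: detection} show that no $v_{i}$ is zero. Thus $r\leq\mu(W)$.
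\end{proof}

\subsection{Coning off hypersurfaces}
The following construction separates the fundamental group from the rest of the problem. It is used again in Section \ref{section: closed primes}.

\begin{Construction}\label{construction: coning}
Let $M$ be a connected manifold and let $B\subset M$ be a properly embedded two-sided hypersurface. Suppose that each component $B_{c}$ is null-homotopic in $M$, and that its two sides belong to different components of $M\setminus B$. Let $\widehat{M}$ be the space obtained by attaching a separate cone to each $B_{c}$. If $Q$ is the closure of a component of $M\setminus B$, let $\widehat{Q}\subset\widehat{M}$ be the union of $Q$ with the adjacent cones. Then $\widehat{M}$ is a graph of spaces with vertex spaces $\widehat{Q}$ and contractible edge spaces. Together with \eqref{eq: cone} this gives
\begin{equation}\label{eq: coning}
M\vee\bigvee_{c}\Sigma B_{c}\;\simeq\;\widehat{M}\;\simeq\;\Gamma\vee\bigvee_{Q}\widehat{Q},
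\end{equation}
where $\Gamma$ is a wedge of circles. Each $\Sigma B_{c}$ is simply connected, because $B_{c}$ is connected.
\end{Construction}

\begin{proof}[Proof of Theorem \ref{thm: finiteness}]
Let $g$ be the least number of generators of $\pi_{1}(M)$. We show that $\nu(M)=g+\mu(M)$ is a bound.

After absorbing an elementary summand into $Z_{1}$, we have $X=M\natural H=Z_{1}\natural\cdots\natural Z_{r}$ with $H$ elementary. Think of $X$ as a ball to which the $Z_{i}$ are attached along disjoint disks $\Delta_{i}$, and make these disks transverse to the disk separating $M$ from $H$. Since $M$ is a retract of $X$, Construction \ref{construction: coning} applies to $B=M\cap\bigcup_{i}\Delta_{i}$.

By \eqref{eq: coning}, the group $\pi_{1}(M)$ is the free product of a free group and the groups $\pi_{1}(\widehat{Q})$. By Grushko's theorem, at most $g$ of the spaces $\widehat{Q}$ fail to be simply connected. By \eqref{eq: coning} and Proposition \ref{prop: simply connected bound}, at most $\mu(M)$ of the others fail to be elementary. It therefore suffices to show that each $Z_{i}$ contains a piece $Q$ for which $\widehat{Q}$ is not elementary.

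Suppose that $Z_{i}$ contains no such piece, and consider the collapse map $\rho:X\to Z_{i}/\Delta_{i}\simeq Z_{i}$. Its restriction to $M$ is constant on $B$, so it extends over $\widehat{M}$. The extension is constant on $\widehat{Q}$ unless $Q\subset Z_{i}$. It is thus elementary on every summand of the right side of \eqref{eq: coning}, and so $\rho|_{M}$ is elementary. Since $X\simeq M\vee H$, the map $\rho$ is elementary. But $\rho$ has a homotopy section, so $Z_{i}$ is elementary, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Suppose that $x_{1}+x_{2}=y_{1}+y_{2}$ in $\mathcal{M}^{\partial}$. By absorbing elementary summands, we can choose representatives with $X_{1}\natural X_{2}\cong Y_{1}\natural Y_{2}$. Theorem \ref{thm: refinement} then gives condition (ii) of Lemma \ref{lemma: monoid}, and Theorem \ref{thm: finiteness} gives condition (iii). The atoms of $\mathcal{M}^{\partial}$ are the classes of the primes.
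\end{proof}

\begin{remark}\label{remark: examples}
The proof shows that $M=(\CP^{n})^{\circ}$ is prime for $n\geq3$. It is not elementary, since it has a non-zero cup square. Suppose it had two non-elementary summands. The proofs above would then give two self-maps of $M\simeq\CP^{n-1}$ that are non-zero on reduced homology and whose composite lies in $J(M,M)$. By the ring structure, both maps are non-zero on $H_{4}(M)=\Z$, whereas $J(M,M)$ acts trivially on this group.
\end{remark}

\section{Cancellation for Closed Manifolds}\label{section: closed}
To deduce Theorem \ref{thm: closed} we must replace an elementary manifold with boundary by a closed elementary manifold. We do this by exchanging one quadrant for a mirror image of its neighbor.

\begin{proof}[Proof of Theorem \ref{thm: closed}]
By hypothesis $N^{\circ}\natural H\cong M^{\circ}\natural Z$ for some elementary $H$ and some $Z$. Rewrite this in terms of interior connected sums as $X=N\#H=M\#Z$. We apply Remark \ref{remark: spheres} to the two separating spheres $\Delta$ and $\Delta'$, with $X_{1}=N^{\circ}$ and $Y_{1}=M^{\circ}$. All of $\partial X$ lies in $Q_{22}$.

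The side $X_{2}$ is the complement of an open ball in $H$. It is homotopy equivalent to $H\vee S^{m-1}$ and so is elementary. By Theorem \ref{thm: refinement} the space $Q_{21}\cup\Cone(A_{1})$ is elementary. Write $H=X_{2}\cup_{\Delta}D^{m}$, and let $G$ be the submanifold $Q_{21}\cup_{A_{1}}D^{m}\subset H$ with its orientation reversed. Then
\[
\partial G=A_{2}\cup_{C}B_{2}\qquad\text{and}\qquad G\simeq Q_{21}\cup\Cone(A_{1}).
\]
Since $A_{2}$ lies in $D^{m}$, formula \eqref{eq: cone} shows that $G\cup\Cone(A_{2})\simeq G\vee\Sigma A_{2}$ is elementary as well.

Replace $Q_{22}$ by $G$. The result is a closed connected manifold $X'$, which still contains $\Delta$ and $\Delta'$ as separating spheres. The sides $X_{1}$ and $Y_{1}$ have not changed, so
\[
X'=N\#E=M\#M',\qquad\text{where } E^{\circ}=Q_{21}\cup_{B_{2}}G.
\]
By Theorem \ref{thm: refinement}, applied this time to $X'$, the manifold $E^{\circ}$ is elementary. Finally, if $[N^{\circ}]=[M^{\circ}]$, then $[M'^{\circ}]=0$ because $\mathcal{M}^{\partial}$ is free.
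\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: cancellation}]
In the free monoid $\mathcal{M}^{\partial}$, either hypothesis gives $[M^{\circ}]=[M'^{\circ}]$. Now apply Theorem \ref{thm: closed}.
\end{proof}

\section{Closed Primes}\label{section: closed primes}
Throughout this section $X$ is a closed connected manifold, and $\Delta,\Delta'$ are separating spheres as in Remark \ref{remark: spheres}. A proper subset of a sphere is null-homotopic in it, so \eqref{eq: cone} gives
\begin{equation}\label{eq: two spheres}
\begin{aligned}
\Delta\cup\Delta'&\;\simeq\;\Delta\vee(\Delta'/C)\;\simeq\;\Delta\vee\Delta'\vee\Sigma C,\\
\Delta\cup B_{i}&\;\simeq\;\Delta\vee(\Delta'/B_{3-i})\;\simeq\;\Delta\vee\Delta'\vee\Sigma B_{3-i}.
\end{aligned}
\end{equation}
In particular these spaces are elementary. Put $n=\lfloor m/2\rfloor$, and let $T=\bigvee_{i\geq1}S^{4i}_{\Q}$ be a wedge of rationalized spheres.

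\subsection{Filling the quadrants}

\begin{proposition}\label{prop: filling}
For each quadrant $Q_{ij}$ there is a simply connected manifold $G_{ij}$ with $\partial G_{ij}=\partial Q_{ij}$, together with a map $G_{ij}\to T$, such that:
\begin{enumerate}
\item[(i)] $H_{l}(T,G_{ij};\Q)=0$ for $l\leq n$;
\item[(ii)] the restriction $B_{i}\to T$ is null-homotopic.
\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry we may take $Q=Q_{11}$. The Pontryagin classes identify $BSO_{\Q}$ with $\prod_{i}K(\Q,4i)$. Let $T\to BSO_{\Q}$ send the $i$th sphere to the $i$th factor by its fundamental class. Let $T'$ be the homotopy pullback of $T\to BSO_{\Q}\leftarrow BSO$. Then $T'$ is simply connected and $T'\to T$ is a rational equivalence. The map $T'\to BSO$ has a simply connected rational fiber, so it is a homology isomorphism with all finite coefficients.

The cofiber of the induced map of Thom spectra is therefore rational. Write $\Omega_{*}(T')$ for the bordism groups of manifolds whose stable tangent bundle is lifted to $T'$. We obtain an exact sequence
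\begin{equation}\label{eq: bordism}
\Omega_{m}^{SO}\longrightarrow H_{m}(BSO_{\Q},T;\Q)\longrightarrow\Omega_{m-1}(T').
\end{equation}
Let $\I\subset\Q[p_{1},p_{2},\dots]$ be the ideal generated by the Pontryagin classes. Then $H^{*}(BSO_{\Q},T;\Q)=\I^{2}$, so the middle term of \eqref{eq: bordism} is dual to the degree $m$ part of $\I^{2}$.

Since $\Delta\cup\Delta'$ is elementary, the map $\Delta\cup\Delta'\to BSO_{\Q}$ classifying $TX$ factors through $\Sigma\Omega BSO_{\Q}$. This is a wedge of rational spheres, and $T\to BSO_{\Q}$ is surjective on homotopy groups, so the map lifts to $T$. Choose a lift. It is null-homotopic on $B_{1}$, which is a proper subset of $\Delta'$. It also makes $\partial Q$ a $T'$-manifold. The bordism class of this manifold is the image under \eqref{eq: bordism} of the functional $\lambda$ on $\I^{2}$ given by evaluation on $[Q,\partial Q]$.

We claim that $\partial Q$ bounds a $T'$-manifold after the lift is changed on a small disk in the interior of $A_{1}$. If $4\nmid m$, the middle term of \eqref{eq: bordism} is zero and no change is needed. Let $m=4k$. Such a change adds to $\lambda$ the Hurewicz image of an arbitrary element of the rational vector space $\pi_{m}(BSO_{\Q},T)$. For $i+j=k$, the top cell of the product map $S^{4i}\times S^{4j}\to BSO_{\Q}$ gives an element that is non-zero on $p_{i}p_{j}$ and zero on all other monomials in $\I^{2}$. We can thus add to $\lambda$ any functional that vanishes on $\I^{3}$. By \eqref{eq: bordism}, it suffices to find a closed manifold whose Pontryagin numbers agree with $\lambda$ on $\I^{3}$.

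Let $a,b,c\in\I$ be homogeneous of total degree $m$, and use the same letters for their values on $TX$. To compute $\lambda(abc)$, one takes a certain lift of $ab$ to $H^{*}(X,\Delta\cup\Delta';\Q)$, multiplies it by $c$, and evaluates on $Q$. Any other lift gives the same answer. Indeed, two lifts differ by a coboundary $\delta\eta$, and $\delta\eta\cdot c=\delta(\eta c)=0$ by Lemma \ref{lemma: basic}(iii). We may therefore use the product of a lift of $a$ to $H^{*}(X,\Delta)$ and a lift of $b$ to $H^{*}(X,\Delta')$. Each of these groups is a direct sum over the two sides of the sphere, and only the components of $a$ on $X_{1}$ and of $b$ on $Y_{1}$ contribute on $Q$. Hence
\[
\lambda(abc)=\int_{X}\pi(a)\,\pi'(b)\,c,
\]
where $\pi$ and $\pi'$ are the projections of $\bigoplus_{0<l<m}H^{l}(X;\Q)$ onto the summands belonging to $X_{1}$ and $Y_{1}$. Theorem \ref{thm: numbers} provides a closed manifold with these numbers. This proves the claim.

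Let $G$ be a $T'$-manifold bounded by $\partial Q$. By surgeries on $0$-spheres and $1$-spheres in its interior, we make $G$ connected and simply connected. Then $\pi_{2}(T',G)\otimes\Q=0$. For $l=3,\dots,n$ in turn, the vector space $\pi_{l}(T',G)\otimes\Q\cong H_{l}(T',G;\Q)$ is finite dimensional, and we kill it by finitely many surgeries on $(l-1)$-spheres. These surgeries lie below the middle dimension and are unobstructed (see \cite{Kr 99}). The resulting manifold, with the composite map $G\to T'\to T$, satisfies (i) and (ii).
\end{proof}

\subsection{Recognizing rationally elementary manifolds}

\begin{proposition}\label{prop: recognition}
The closed manifold obtained from $X$ by replacing every $Q_{ij}$ by $G_{ij}$ is rationally elementary.
\end{proposition}

\begin{proof}
The sphere $\Delta$ splits this manifold into two connected summands, and it suffices to treat one of them. Call it $E$. Dropping the index $i$, we have $E^{\circ}=G_{1}\cup_{B}G_{2}$ and $\partial E^{\circ}=\Delta$. By Remark \ref{remark: spheres}, applied to the new manifold, $B$ is null-homotopic in $E^{\circ}$. Construction \ref{construction: coning} gives
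\begin{equation}\label{eq: E and P}
E^{\circ}\vee\bigvee_{c}\Sigma B_{c}\;\simeq\;\Gamma\vee U,\qquad U=\widehat{G}_{1}\vee\widehat{G}_{2}.
\end{equation}
The space $U$ is simply connected. We will prove that it is rationally a wedge of spheres, which implies the proposition. From now on homology has rational coefficients. Let $h:E^{\circ}\to U$ be the map given by \eqref{eq: E and P}. It is injective on $H_{l}$ for $l\geq2$. We need two facts about $U$.

\begin{enumerate}
\item[(a)] \emph{The space $\widetilde{H}_{*}(U)$ is spanned by spherical classes and the subspaces $h_{*}H_{l}(E^{\circ})$, $2\leq l\leq m-2$.}

By \eqref{eq: E and P}, the remaining classes come from the $\Sigma B_{c}$ and from $H_{m-1}(E^{\circ})$. The latter are carried by $\Delta\cup B$, because
\[
H_{m-1}(E^{\circ},\Delta\cup B)\cong H^{1}(G_{1})\oplus H^{1}(G_{2})=0.
\]
Both kinds are spherical in $U$, by \eqref{eq: two spheres} and Lemma \ref{lemma: basic}(iii).

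\item[(b)] \emph{There is a map from $U$ to a wedge of rational spheres that is injective on $H_{l}$ for $l<n$.}

The map $G_{j}\to T$ extends to $\widehat{G}_{j}\to T\cup\bigcup_{c}\Cone(B_{c})$, with the same relative homology. By Proposition \ref{prop: filling}(ii) the target is homotopy equivalent to $T\vee\bigvee_{c}\Sigma B_{c}$. Rationalize the target and use Proposition \ref{prop: filling}(i).
\end{enumerate}

Let $(\mathbb{L}(V),\partial)$ be the minimal Quillen model of $U$ (see \cite[\S24]{FHT 01}). Thus $V_{l-1}=\widetilde{H}_{l}(U)$, and we regard the free graded Lie algebra $\mathbb{L}(V)$ as a subspace of the tensor algebra. We must show that $\partial=0$. Suppose otherwise, and let $\partial_{k}:V\to V^{\otimes k}$, $k\geq2$, be the non-zero component of least length. A spherical class is the linear part of a cycle, so $\partial_{k}$ vanishes on spherical classes.

Let $w\in\mathbb{L}(V)$ be a cycle of degree $m-2$ representing $h|_{\Delta}$. Its linear part is zero, since $\Delta$ bounds in $E^{\circ}$. Up to the usual signs, its quadratic part $w_{2}$ is the reduced diagonal of the top cell of $U\cup_{h|_{\Delta}}D^{m}$, which is the image of the reduced diagonal of $[E]$. Since $H_{1}(U)=0$, Poincar\'e duality for $E$ gives
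\[
w_{2}=\sum_{s}x_{s}\otimes y_{s},
\]
where $\{x_{s}\}$ and $\{y_{s}\}$ are both bases of $\bigoplus_{2\leq l\leq m-2}h_{*}H_{l}(E^{\circ})\subset V$. Put
\[
\Phi=\sum_{s}\partial_{k}x_{s}\otimes y_{s}\;\in\;V^{\otimes(k+1)}.
\]
The tensor $w_{2}$ is graded antisymmetric. Hence $(1\otimes\partial_{k})w_{2}=-t\Phi$, where $t$ is the cyclic permutation, with Koszul signs, that moves the last factor to the front. The length $k+1$ part of the equation $\partial w=0$ therefore reads $\Phi=t\Phi$.

Let $V'\subset V$ be the part in degrees at most $n-2$. The map in (b) is modelled by a morphism to a free Lie algebra with zero differential. Its linear part $\phi$ is injective on $V'$ and satisfies $\phi^{\otimes k}\partial_{k}=0$. Since $\phi$ preserves degrees, $\partial_{k}$ has zero component in $(V')^{\otimes k}$. So $\Phi$ has zero component in $(V')^{\otimes k}\otimes V$.

On the other hand, $\Phi$ has degree $m-3\leq2n-2$, and each of its monomials has at least three factors, all of positive degree. At most one factor of a monomial can thus have degree $n-1$ or more. Cyclic invariance lets us move that factor to the last position, and we conclude that $\Phi=0$. Hence $\partial_{k}x_{s}=0$ for all $s$. By (a) this gives $\partial_{k}=0$, a contradiction.
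\end{proof}

\subsection{Proof of Theorem \ref{thm: closed primes}}
We verify conditions (ii) and (iii) of Lemma \ref{lemma: monoid} for $\mathcal{M}^{\Q}$.

An equation $x_{1}+x_{2}=y_{1}+y_{2}$ is represented by a closed manifold $X$ with two separating spheres. For a set $S$ of indices, now let $X(S)$ be the closed manifold obtained from $X$ by replacing $Q_{ij}$ by $G_{ij}$ for all $ij\notin S$. It contains both spheres, and each side of either sphere depends only on which of its two quadrants have been replaced. By Proposition \ref{prop: recognition}, the manifold $X(\emptyset)$ is rationally elementary, and so are the four summands cut off from it by the spheres. The calculation \eqref{eq: two cuts}--\eqref{eq: row}, with $\#$ in place of $\natural$, shows that the classes $z_{ij}=[X(\{ij\})]$ satisfy $x_{i}=z_{i1}+z_{i2}$ and $y_{j}=z_{1j}+z_{2j}$. This is (ii).

For (iii), suppose that $M\#E\cong Z_{1}\#\cdots\#Z_{r}\#E'$, where $E$ and $E'$ are rationally elementary and no $Z_{i}$ is. The property of being rationally elementary is invariant under $\sim$ and passes to sums and summands. So each $Z_{i}^{\circ}$ has a prime factor that is not rationally elementary, while $E^{\circ}$ has none. By Theorem \ref{thm: main}, the number $r$ is at most the number of prime factors of $M^{\circ}$. \qed

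\section{Diffeomorphism Groups}\label{section: diffeomorphisms}
We finish by showing that the prime summands are respected by diffeomorphisms. Let $\Diff(M,D^{m-1})$ be the group of diffeomorphisms of $M$ that fix a neighborhood of a disk in the distinguished boundary component. By Theorem \ref{thm: main} we can write
\[
X=M\natural H=P_{1}\natural\cdots\natural P_{r}\natural H',
\]
with the $P_{i}$ prime and $H,H'$ elementary. We extend each $f\in\Diff(M,D^{m-1})$ over $X$ by the identity on $H$. Let $\iota_{i}:P_{i}\to X$ be the inclusion, and let $q_{j}:X\to P_{j}\subset X$ be the map that collapses all other summands.

\begin{theorem}\label{thm: permutation}
For each $f$ and $i$ there is exactly one $j=\sigma_{f}(i)$ such that $q_{j}f\iota_{i}$ is not elementary, and for this $j$ we have $P_{j}\sim P_{i}$. The assignment $f\mapsto\sigma_{f}$ is a homomorphism from $\pi_{0}\Diff(M,D^{m-1})$ to the symmetric group $\mathfrak{S}_{r}$.
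\end{theorem}

\begin{proof}
Fix $f$, $i$ and $j$. Apply Construction \ref{construction: quadrants} with $X_{1}=f(P_{i})$ and $Y_{1}=P_{j}$, and let $\bar{q}_{j}:X\to Y_{2}\subset X$ be the map that collapses $P_{j}$. Put $U_{l}=Z_{1l}\cap Y_{l}$. By \eqref{eq: row} and Lemma \ref{lemma: basic}(ii), a map defined on $X$ is elementary on $X_{1}$ if and only if it is elementary on both $U_{1}$ and $U_{2}$. The map $q_{j}$ is the inclusion on $U_{1}$ and is null-homotopic on $U_{2}$, and the reverse holds for $\bar{q}_{j}$. For any map $u$ defined on $X$, it follows that
\begin{equation}\label{eq: components}
uq_{j}f\iota_{i}\text{ is elementary}\iff u|_{U_{1}}\text{ is},\qquad u\bar{q}_{j}f\iota_{i}\text{ is elementary}\iff u|_{U_{2}}\text{ is}.
\end{equation}
In particular, $uf\iota_{i}$ is elementary if $uq_{j}f\iota_{i}$ and $u\bar{q}_{j}f\iota_{i}$ are. Apply this for $j=1,\dots,r$ in turn, with $u\bar{q}_{1}\cdots\bar{q}_{j-1}$ in place of $u$. Since $\bar{q}_{1}\cdots\bar{q}_{r}$ factors through $H'$, we obtain:
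\begin{equation}\label{eq: some component}
\text{if $uf\iota_{i}$ is not elementary, then $uq_{j}f\iota_{i}$ is not elementary for some $j$.}
\end{equation}

The map $f\iota_{i}$ has a left homotopy inverse, so it is not elementary. By \eqref{eq: some component}, some $q_{j}f\iota_{i}$ is not elementary. For this $j$, \eqref{eq: components} shows that $Z_{11}$ is not elementary. Since $P_{i}$ and $P_{j}$ are prime, we get $P_{i}\sim Z_{11}\sim P_{j}$, and $Z_{12}$ is elementary. Then $\bar{q}_{j}f\iota_{i}$ is elementary by \eqref{eq: components}, and so is $q_{k}f\iota_{i}\simeq q_{k}\bar{q}_{j}f\iota_{i}$ for every $k\neq j$. This proves the first assertion.

Clearly $\sigma_{f}$ depends only on the homotopy class of $f$, and $\sigma_{\Id}=\Id$. Let $k=\sigma_{gf}(i)$. By \eqref{eq: some component} with $u=q_{k}g$, some $q_{k}gq_{j}f\iota_{i}$ is not elementary. This map factors through both $q_{j}f\iota_{i}$ and $q_{k}g\iota_{j}$, so $j=\sigma_{f}(i)$ and $k=\sigma_{g}(j)$. Thus $\sigma_{gf}=\sigma_{g}\sigma_{f}$, and each $\sigma_{f}$ is a permutation.
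\end{proof}

\begin{corollary}
Let $P$ be prime. For all $g$, the map
\[
H_{k}(\BDiff(P^{\natural g},D^{m-1});\Z)\longrightarrow H_{k}(B\mathfrak{S}_{g};\Z)
\]
is surjective when $k\leq m-2$.
\end{corollary}

\begin{proof}
Attach copies of $P$ to a ball at the points of a configuration in $\R^{m-1}\cong\partial D^{m}\setminus D^{m-1}$. This defines a map from the space of unordered configurations of $g$ points to $\BDiff(P^{\natural g},D^{m-1})$. Its composite with the map to $B\mathfrak{S}_{g}$ classifies the covering by ordered configurations. The ordered configuration space is $(m-3)$-connected, so the composite is $(m-2)$-connected.
\end{proof}

\appendix
\section{The Pontryagin Numbers of a Quadrant}\label{appendix}
In this appendix we prove the realization theorem used in Proposition \ref{prop: filling}. Let $X$ be a closed connected manifold of dimension $m=4k$, with two connected sum decompositions. Each makes $X^{\circ}$ a wedge of two spaces. Let $\pi,\pi':X^{\circ}\to X^{\circ}$ be the projections onto the first summands. We use the same letters for the induced endomorphisms of
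\[
\widetilde{H}^{*}(X^{\circ};\Q)=\bigoplus_{0<l<m}H^{l}(X;\Q).
\]
As before, $\I$ is the ideal generated by the Pontryagin classes.

\begin{theorem}\label{thm: numbers}
There is a closed oriented $m$-manifold $N$ such that
\[
\int_{N}abc=\int_{X}\pi(a)\,\pi'(b)\,c
\]
for all homogeneous $a,b,c\in\I$ of total degree $m$.
\end{theorem}

\subsection{The Hattori--Stong theorem}
Write the total Pontryagin class formally as $\prod_{j}(1+x_{j}^{2})$. Let $e_{i}$ be the $i$th elementary symmetric function of the variables $y_{j}=e^{x_{j}}+e^{-x_{j}}-2$, and let $\widehat{A}=\prod_{j}\frac{x_{j}/2}{\sinh(x_{j}/2)}$. Let $\Lambda\subset H_{m}(BSO;\Q)$ be the lattice of classes represented by the tangent bundles of closed oriented manifolds.

\begin{theorem}[{Stong \cite[p.~207]{Sto 68}}]\label{thm: Stong}
A class $x\in H_{m}(BSO;\Q)$ lies in $\Lambda$ if and only if every monomial in the $p_{i}$ takes an integer value on $x$, and $\langle z\widehat{A},x\rangle\in\Z[\frac12]$ for every $z\in\Z[e_{1},e_{2},\dots]$.
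\end{theorem}

This is often stated with the $L$-class in place of $\widehat{A}$, as in \cite{Su 14}. The two forms are equivalent, because $L/\widehat{A}=\prod_{j}(1+y_{j}/2)(1+y_{j}/4)^{-1/2}$ is a unit of $\Z[\frac12][[e_{1},e_{2},\dots]]$.

We also need the integrality theorem of Borel and Hirzebruch \cite[\S25]{BH 59}: for a complex vector bundle $\xi$ over a closed oriented manifold $X$, one has $\int_{X}\widehat{A}(TX)\operatorname{ch}(\xi)\in\Z[\frac12]$. If $\zeta$ is a stable oriented vector bundle, then $e_{i}(\zeta)$ is the Chern character of a virtual bundle. Hence
\begin{equation}\label{eq: integrality}
\int_{X}\widehat{A}(TX)\,z(\zeta)\in\Z[\tfrac12]\qquad\text{for all } z\in\Z[e_{1},e_{2},\dots].
\end{equation}

\subsection{An $\ell$-adic idempotent}
Classes from different summands of a connected sum have zero product. So $\pi$ is an idempotent ring endomorphism of $\widetilde{H}^{*}(X^{\circ};\Q)$, it is self-adjoint for the Poincar\'e pairing, and
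\[
\pi(ab)=\pi(a)b=a\pi(b).
\]
The same holds for $\pi'$. It follows that $\theta=\pi\pi'\pi$ is a self-adjoint ring endomorphism, induced by a self-map of $X^{\circ}$, and that $\theta^{s}(ab)=\pi(a)\pi'(b)$ for all $s\geq1$.

Fix a prime $\ell$. For any endomorphism of a finitely generated $\Z_{\ell}$-module, the powers with exponent $s!$ converge to an idempotent. Let $\varepsilon=\lim_{s}\theta^{s!}$, acting on $[X^{\circ},BSO]\otimes\Z_{\ell}$ and on $\widetilde{H}^{*}(X^{\circ};\Z_{\ell})$. On $\widetilde{H}^{*}(X^{\circ};\Q_{\ell})$ it is a self-adjoint idempotent ring endomorphism. For classes $a,b,c$ of positive degree and total degree $m$ we thus have
\begin{equation}\label{eq: cubic}
\int_{X}\varepsilon(a)\,\varepsilon(b)\,\varepsilon(c)=\int_{X}\varepsilon(ab)\,c=\int_{X}\pi(a)\,\pi'(b)\,c.
\end{equation}

Rational characteristic classes are polynomials in the components of the Pontryagin character $\ph$, which is additive. They therefore extend continuously to $[X,BSO]\otimes\Z_{\ell}$, with values in $H^{*}(X;\Q_{\ell})$. Since $\pi_{m-1}(BSO)=0$, every stable oriented bundle over $X^{\circ}$ extends over $X$. Choose $\zeta\in[X,BSO]\otimes\Z_{\ell}$ extending $\varepsilon(TX|_{X^{\circ}})$. Then
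\begin{equation}\label{eq: classes of zeta}
a(\zeta)=\varepsilon(a(TX))\qquad\text{for all } a\in\I \text{ of degree less than } m.
\end{equation}
Define $x_{\zeta}\in H_{m}(BSO;\Q_{\ell})$ by $\langle a,x_{\zeta}\rangle=\int_{X}a(\zeta)$.

\begin{lemma}\label{lemma: local realization}
The extension $\zeta$ can be chosen so that $x_{\zeta}\in\Lambda\otimes\Z_{\ell}$.
\end{lemma}

\begin{proof}
By continuity, every monomial in the $p_{i}$ takes a value in $\Z_{\ell}$ on $x_{\zeta}$. For $\ell=2$ this is all that Theorem \ref{thm: Stong} requires. Let $\ell$ be odd. We must arrange that $\langle z\widehat{A},x_{\zeta}\rangle\in\Z_{\ell}$ for all $z\in R=\Z_{\ell}[[e_{1},e_{2},\dots]]$.

Suppose first that $z$ has zero constant term. The class $\widehat{A}(TX)-\widehat{A}(\zeta)$ also has zero constant term. By \eqref{eq: classes of zeta}, its components of degree less than $m$ lie in the kernel of $\varepsilon$, while those of $z(\zeta)$ lie in the image of $\varepsilon$. The kernel and the image are orthogonal. By \eqref{eq: integrality} and continuity,
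\begin{equation}\label{eq: reduced integrality}
\langle z\widehat{A},x_{\zeta}\rangle=\int_{X}\widehat{A}(TX)\,z(\zeta)\in\Z_{\ell}.
\end{equation}
This holds for every choice of the extension $\zeta$.

It remains to treat $z=1$. Let $t$ be an odd positive integer that generates $(\Z/\ell^{2})^{\times}$, and put
\[
\rho=\prod_{j}\frac{\sinh(tx_{j}/2)}{t\sinh(x_{j}/2)}.
\]
Each factor is a polynomial in $y_{j}$ over $\Z[1/t]$ with constant term $1$, so $\rho$ is a unit of $R$. In degree $m$, the class $\rho^{-1}\widehat{A}$ equals $t^{2k}\widehat{A}$. Taking $z=\rho^{-1}-1$ in \eqref{eq: reduced integrality} gives
\[
(t^{2k}-1)\,\langle\widehat{A},x_{\zeta}\rangle\in\Z_{\ell}.
\]
If $\ell-1$ does not divide $2k$, then $t^{2k}-1$ is a unit and we are done. Otherwise $t^{2k}-1$ has valuation $1+v_{\ell}(k)$, so $\langle\widehat{A},x_{\zeta}\rangle$ has valuation at least $-1-v_{\ell}(k)$.

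In that case let $\gamma$ be the pullback of a generator of $\pi_{m}(BSO)$ along the collapse map $X\to S^{m}$. By Bott periodicity $\int_{X}\ph(\gamma)$ is $\pm1$ or $\pm2$. For $s\in\Z_{\ell}$, the element $\zeta+s\gamma$ is another extension, and passing to it changes $\langle\widehat{A},x_{\zeta}\rangle$ by
\[
-s\,\frac{\mathrm{B}_{2k}}{4k}\int_{X}\ph(\gamma),
\]
where $\mathrm{B}_{2k}$ is the Bernoulli number. By the von Staudt--Clausen theorem, $\mathrm{B}_{2k}/4k$ has valuation exactly $-1-v_{\ell}(k)$. We can therefore choose $s$ so that $\langle\widehat{A},x_{\zeta+s\gamma}\rangle=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: numbers}}
By \eqref{eq: cubic} and \eqref{eq: classes of zeta}, the restriction of $x_{\zeta}$ to the degree $m$ part of $\I^{3}$ is the functional
\[
\lambda(abc)=\int_{X}\pi(a)\,\pi'(b)\,c.
\]
This functional is rational and does not depend on $\ell$. Let $\Lambda'$ be the lattice obtained by restricting the elements of $\Lambda$ to $\I^{3}$. By Lemma \ref{lemma: local realization}, we have $\lambda\in\Lambda'\otimes\Z_{\ell}$ for every prime $\ell$. Hence $\lambda\in\Lambda'$, which is the assertion of the theorem. \qed

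\end{document}
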